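\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\hf}{\tfrac12}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]
\title{A proof of the Intersection--Union Product Conjecture}
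\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Call a family of subsets of $[n]$ a $(p,q)$-family if any two of its members have at least $p$ common elements and at least $q$ common non-elements. We show that for all positive integers $p,q$ and all $n\ge p+q$, some largest $(p,q)$-family is a product of two Katona families on disjoint sets. This settles Frankl's Intersection--Union Product Conjecture. For $p,q\ge2$ the conjecture was known when $n$ is very close to $p+q$ and, by recent work of Chang, Frankl and Wang, when $n\ge2^{15}(p+q-2)^3$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Write $[n]=\{1,\ldots,n\}$ and $[a,b]=\{a,\ldots,b\}$ for sets of consecutive coordinates. A family $\cF\subseteq2^{[n]}$ is \emph{$p$-intersecting} if any two of its members, not necessarily distinct, share at least $p$ elements. It is \emph{$q$-union} if the union of any two members misses at least $q$ elements of $[n]$, and it is a \emph{$(p,q)$-family} if both conditions hold. We measure families by $\mu(\cF)=2^{-n}|\cF|$, and we denote by $w(n,t)$ the largest measure of a $t$-intersecting family in $2^{[n]}$.

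An integer $m$ is \emph{admissible} for $t$ if $m\ge t$ and $m\equiv t\pmod2$. If $U\subseteq[n]$ and $|U|$ is admissible for $t$, then the \emph{Katona family}
\[
 \cK(n,U,t)=\{K\subseteq[n]:|K\cap U|\ge(|U|+t)/2\}
\]
is $t$-intersecting. Katona proved that no construction does better.

\begin{theorem}[\cite{K1}]\label{thm:katona}
If $m$ is admissible for $t\ge1$, then
\[
 w(m,t)=w(m+1,t)=\mu(\cK(m,[m],t))=2^{-m}\sum_{i\le(m-t)/2}\binom mi .
\]
\end{theorem}

He later raised the two-sided question.

\begin{problem}[Katona \cite{K2}]
For positive integers $p,q$ and $n\ge p+q$, find the largest measure $w(n,p,q)$ of a $(p,q)$-family in $2^{[n]}$.
\end{problem}

The value $w(n,1,1)=1/4$ is due to Daykin and Lov\'asz \cite{DL} and to Seymour \cite{Se}. Frankl \cite{F1} proved Katona's conjecture that
\begin{equation}\label{eq:frankl}
 w(n,1,q)=\hf\,w(n-1,q).
\end{equation}
Since complementation gives $w(n,p,q)=w(n,q,p)$, this covers $\min\{p,q\}=1$.

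In general, split $[n]$ into two parts $X,Y$, and choose a $p$-intersecting $\cA\subseteq2^X$ and a $q$-union $\cB\subseteq2^Y$. The product $\{A\cup B:A\in\cA,\ B\in\cB\}$ is a $(p,q)$-family. Frankl's Intersection--Union Product Conjecture says that one of these products is always optimal. It was posed for $p=q=2$ in \cite{F1}, and the general form is stated, for instance, in \cite{FK}. The problem was also studied by Bang, Sharp and Winkler \cite{BSW}, and Ahlswede, Bey, Engel and Khachatrian \cite{ABEK} obtained an asymptotic form of their conjecture.

Exact results for $p,q\ge2$ were known at the two ends of the range. Frankl and Wang \cite{FW} handled $n$ up to about $p+q+\frac12(p+q)^{1/3}$. Chang, Frankl and Wang \cite{CFW} proved the conjecture for $n\ge2^{15}(p+q-2)^3$, using the analysis of Boolean functions.

Here we prove the conjecture with no restriction on the parameters.

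\begin{theorem}\label{thm:main}
For all positive integers $p,q$ and all $n\ge p+q$,
\[
 w(n,p,q)=\max_{\substack{n_1+n_2=n\\ n_1\ge p,\ n_2\ge q}}w(n_1,p)\,w(n_2,q).
\]
\end{theorem}

The proof also finds an optimal partition. For $m$ admissible for $t$, put
\[
 \gamma(m,t)=\frac{w(m+2,t)}{w(m,t)}-1 .
\]
Starting from $(x_0,y_0)=(p,q)$, always enlarge the block with the larger relative gain:
\begin{equation}\label{eq:greedy}
 (x_{i+1},y_{i+1})=
 \begin{cases}
 (x_i,\ y_i+2)&\text{if }\gamma(x_i,p)\le\gamma(y_i,q),\\
 (x_i+2,\ y_i)&\text{otherwise.}
 \end{cases}
\end{equation}

\begin{theorem}\label{thm:greedy}
Let $p,q\ge2$, $n\ge p+q$ and $j=\lfloor(n-p-q)/2\rfloor$. Then
\[
 w(n,p,q)=w(x_j,p)\,w(y_j,q).
\]
\end{theorem}

We do not attempt to describe all extremal families. As in \cite{CFW}, only one parity needs to be treated.

\begin{fact}\label{fact:parity}
If $w(n,p,q)\le w(x_j,p)w(y_j,q)$ whenever $n-p-q=2j+1$, then the same bound holds whenever $n-p-q=2j$.
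\end{fact}
\begin{proof}
If $\cF\subseteq2^{[n]}$ is a $(p,q)$-family, then $\{F\subseteq[n+1]:F\cap[n]\in\cF\}$ is a $(p,q)$-family of the same measure. Hence $w(n,p,q)\le w(n+1,p,q)$.
\end{proof}

Our argument is elementary and does not use the analytic estimates of \cite{CFW}. Its two basic operations, Lemmas~\ref{lem:remove} and~\ref{lem:absorb}, are versions for functions of the generating-set method \cite{AK1} and the pushing--pulling method \cite{AK2} of Ahlswede and Khachatrian. These methods have been applied to weighted one-sided problems by Filmus \cite{Fi} and by Gu and Wu \cite{GW}, and generating sets also appear in \cite{CFW}. The main new step is to apply one operation to the intersection condition and the other to the union condition, with probabilities chosen so that the gain covers the loss on every pair of complementary sets.

Section~\ref{sec:prelim} contains the definitions, an outline of the proof and the binomial estimates. In Section~\ref{sec:reduction} we replace families by pairs of functions. Section~\ref{sec:transfer} proves the main inequality for such pairs, and Section~\ref{sec:completion} deduces the two theorems. The binomial estimates are proved in the appendix.

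\section{Preliminaries and proof overview}\label{sec:prelim}

Until Section~\ref{sec:completion}, the integers $p,q\ge2$ are fixed.

\subsection{Notation and definitions}

A \emph{half-integer} is an element of $\frac12+\Z$. We set $\binom Ni=0$ unless $0\le i\le N$, and $\binom N{\le j}=\sum_{i\le j}\binom Ni$. For $F\subseteq[d]$ let $S_d(F)=|F|-d/2$. The complement $F^c$ is always taken in the ground set of the function under discussion.

A function $u:2^{[d]}\to\R$ is \emph{odd} if $u(F^c)=-u(F)$ for all $F$. It is \emph{rising} if it is odd and
\[
 0\le u(F\cup\{i\})-u(F)\le1\qquad\text{for all }F\text{ and all }i\notin F,
\]
and it is \emph{falling} if $-u$ is rising. For example, $S_d$ is rising.

For $t\ge2$ and $N\ge0$, let $\Lambda_{N,t}=\frac{t-N}2+\Z$. Let $\Phi_{N,t}:\R\to[0,1]$ be the function which is linear between consecutive points of $\Lambda_{N,t}$ and satisfies
\[
 \Phi_{N,t}\Bigl(\frac{t-N}2+j\Bigr)=2^{-N}\binom N{\le j}\qquad(j\in\Z).
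\]
It is non-decreasing. By Pascal's rule,
\begin{equation}\label{eq:pascal}
 \Phi_{N+1,t}(u)=\hf\bigl(\Phi_{N,t}(u-\hf)+\Phi_{N,t}(u+\hf)\bigr)\qquad(u\in\R),
\end{equation}
and consequently
\begin{equation}\label{eq:agree}
 \Phi_{N+1,t}(u)=\Phi_{N,t}(u)\qquad(u\in\Lambda_{N+1,t}).
\end{equation}
If $N$ is admissible for $t$, then $\Lambda_{N,t}=\Z$ and $\Phi_{N,t}(0)=w(N,t)$ by Theorem~\ref{thm:katona}.

\begin{definition}
A \emph{pair} on $[d]$ is a couple $(h,g)$ of functions on $2^{[d]}$ with $h$ rising and $g$ falling. For integers $x,y\ge0$, its \emph{value} is
\[
 V_{x,y}(h,g)=2^{-d}\sum_{F\subseteq[d]}\Phi_{x,p}(h(F))\,\Phi_{y,q}(g(F)).
\]
The largest value of a pair on $[d]$, which exists by compactness, is denoted by $M_d(x,y)$.
\end{definition}

The \emph{mirror image} of $u$ is $\tilde u(F)=u(\{d+1-i:i\in F^c\})$. The map $(h,g)\mapsto(\tilde g,\tilde h)$ sends pairs to pairs and preserves the value, provided that $(p,x)$ and $(q,y)$ are exchanged. So each statement below has a mirror version, in which $h$ and $g$ exchange roles and the order of the coordinates is reversed.

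\subsection{Shifting}

A function $u$ on $2^{[d]}$ is \emph{left-shifted} if $u(F\cup\{i\})\ge u(F\cup\{j\})$ whenever $i<j$ and $i,j\notin F$. This property is preserved by mirror images. A family is left-shifted if its indicator is. By the shifting technique (see \cite{F87}), every $(p,q)$-family can be turned into a left-shifted $(p,q)$-family of the same size. The usual two-point rearrangement does the same for pairs.

\begin{lemma}\label{lem:shift}
For every pair $(h,g)$ there is a pair $(h^*,g^*)$ of left-shifted functions, with the same ranges as $h$ and $g$, such that $V_{x,y}(h^*,g^*)\ge V_{x,y}(h,g)$. If $h$ does not depend on the last $a$ coordinates, then neither does $h^*$. If $g$ does not depend on the first $b$ coordinates, then neither does $g^*$.
\end{lemma}
\begin{proof}
Fix $i<j$. For each $F$ avoiding $i$ and $j$, reorder the values of $h$ at $F\cup\{i\}$ and $F\cup\{j\}$ so that the larger one is at $F\cup\{i\}$, and do the same for $g$. Both functions remain odd. The bounds on increments in the directions $i,j$ are symmetric in the two reordered values, and the bounds in other directions pass to maxima and minima. So we still have a pair, and by the rearrangement inequality its value has not decreased.

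If $h$ does not depend on $j$, or $g$ does not depend on $i$, then that function is unchanged. This implies that the two independence properties are preserved. Each non-trivial step decreases $\sum_F(h(F)+g(F))\sum_{i\in F}i$, and there are finitely many rearrangements, so the process stops.
\end{proof}

Write $F\preceq F'$ if $F'$ arises from $F$ by a sequence of steps, each deleting an element or replacing an element by a smaller one not in the set. A function is \emph{$\preceq$-monotone} if it is non-decreasing with respect to $\preceq$. We call a function \emph{standard} if it is falling and left-shifted. Standard functions are $\preceq$-monotone. Note that $h$ is rising and left-shifted if and only if $h-S_d$ is standard.

\subsection{Windows}

For a function $u$ on $2^{[d]}$, define functions on $2^{[d-1]}$ by
\[
 u_0(F)=u(F),\qquad u_1(F)=u(F\cup\{d\}).
\]
If $g$ is standard, then $g_0$ and $g_1$ are $\preceq$-monotone, $g_1\le g_0\le g_1+1$, and $g_0(F^c)=-g_1(F)$. The \emph{window} of $g$ at $F\subseteq[d-1]$ is the non-empty real interval $[g_0(F)-\frac12,\ g_1(F)+\frac12]$.

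\begin{lemma}\label{lem:window}
Let $g$ be standard on $2^{[d]}$. Let $g'$ be an odd $\preceq$-monotone function on $2^{[d-1]}$ whose value at each $F$ lies in the window of $g$ at $F$. Then $g'$ is standard.
\end{lemma}
\begin{proof}
Only the size of the increments needs checking. For $i\in[d-1]\setminus F$, since $g$ is left-shifted,
\[
 g'(F)-g'(F\cup\{i\})\le g(F\cup\{d\})+\hf-g(F\cup\{i\})+\hf\le1.\qedhere
\]
\end{proof}

In particular, $g'$ is standard if its values lie in the windows and it is an odd non-decreasing function of $g_0+g_1$.

\subsection{Proof overview}

One should think of $V_{x,y}(h,g)$ as the measure of a family in which $x$ coordinates have been given to the intersection condition, $y$ coordinates have been given to the union condition, and $d$ coordinates are undecided. Each of the two linear interpolations accounts for one further coordinate. For odd $n-p-q\ge3$, Proposition~\ref{prop:reduction} shows that
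\[
 w(n,p,q)\le M_{n-p-q-2}(p,q).
\]
The heart of the proof is Proposition~\ref{prop:transfer}: if $x,y$ are admissible, $d\ge3$ is odd and $\gamma(x,p)\le\gamma(y,q)$, then
\[
 M_d(x,y)\le M_{d-2}(x,y+2).
\]
In the opposite case the mirror version applies. So we can follow the sequence \eqref{eq:greedy} until no undecided coordinates remain.

To prove the proposition, we randomly remove the coordinates $d$ and $d-1$ from $h$ and absorb them into the second block. Removing $d-1$ costs nothing, for reasons of parity. Removing $d$ causes a loss, but only on the sets where $h$ locally agrees with $S_d$. There are two sources of gain. Where $g$ depends on a removed coordinate, a negative correlation between the two factors disappears. Where it does not, the second block has really grown.

The hypothesis $\gamma(x,p)\le\gamma(y,q)$ balances gain and loss near $g=0$. Away from $g=0$, we arrange that the whole loss falls on the sets with $g<0$. This at most doubles the loss there, but away from $g=0$ both coordinates produce a gain.

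\subsection{Binomial estimates}\label{subsec:binomial}

Let $x=p+2r$ and $y=q+2s$ with integers $r,s\ge0$. We use the following notation here, in Section~\ref{sec:transfer} and in the appendix:
\begin{gather*}
 A=\Phi_{x,p},\qquad B=\Phi_{y,q},\qquad B'=\Phi_{y+1,q},\qquad B''=\Phi_{y+2,q},\\
 \gamma_A=\gamma(x,p),\qquad \gamma_B=\gamma(y,q),\\
 \rho=\frac{p+r}{r+1}>1,\qquad \pi_0=\frac1{1+\rho}=\frac{r+1}{x+1},\qquad
 \eta=\frac12-\pi_0=\frac{\rho-1}{2(\rho+1)}.
\end{gather*}
(The primes do not denote derivatives.) For $k\in\Z$ let
\[
 D(k)=A(k+\hf)-A(k-\hf),\qquad \bar A(k)=A(k-\hf)+\pi_0D(k),
\]
and set
\[
 K=\frac{A(0)}{D(0)},\qquad \lambda=K\,\frac{\rho^2-1}{2\rho}.
\]
Finally, for $0\le j\le N$ let
\[
 Q(N,j)=\binom N{\le j}\Big/\binom Nj=\sum_{i=0}^j\ \prod_{a=0}^{i-1}\frac{j-a}{N-j+a+1}.
\]
The last expression shows that $Q$ is non-decreasing in $j$ and non-increasing in $N$. The next two lemmas are proved in Appendix~\ref{app:binomial}.

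\begin{lemma}\label{lem:A}
For every $k\in\Z$,
\begin{equation}\label{eq:Ak}
 A(k)=A(k-\hf)+\frac{r+1+k}{x+1}D(k).
\end{equation}
Moreover,
\begin{equation}\label{eq:gammaA}
 \gamma_A=\frac\eta K=\frac{p-1}{4(r+1)Q(x,r)}\le\frac{\rho-1}4,\qquad K\ge\pi_0,\qquad 0<\lambda\le1.
\end{equation}
For integers $k\ge0$,
\begin{equation}\label{eq:kpos}
 D(k)\ge D(-k),\qquad \bar A(k)\ge KD(k).
\end{equation}
For all $k\in\Z$ and all real $c$ with $0\le c\le1$,
\begin{equation}\label{eq:pair}
 (1+\lambda c)\bar A(k)+(1-\lambda c)\bar A(-k)\ge K\bigl((1+c)D(k)+(1-c)D(-k)\bigr).
\end{equation}
\end{lemma}

Of course, Lemma~\ref{lem:A} also applies with $(q,y,s)$ in place of $(p,x,r)$.

\begin{lemma}\label{lem:B}
Put $\delta=B(\frac12)-B(-\frac12)$, $\nu_-=\frac{s+1}{s+q+1}$ and $\nu_+=\frac{s+q}{s+2}$. The function $B'$ agrees with $B$ at the half-integers. Its slopes on the intervals $[-\frac32,-\frac12]$, $[-\frac12,\frac12]$, $[\frac12,\frac32]$ are $\nu_-\delta\le\delta\le\nu_+\delta$. Also
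\begin{equation}\label{eq:gammaB}
 B'(0)-B(0)=\gamma_BB(0)=\frac{(q-1)\delta}{2(y+1)},\qquad
 \gamma_BB(-\hf)\le\frac{(q-1)\delta}{4(s+q+1)}.
\end{equation}
If $\gamma_A\le\gamma_B$, then
\begin{equation}\label{eq:ratio}
 B(v+1)\ge\rho B(v)\quad(v\in\hf\Z,\ v<0),\qquad
 B'(j+1)\ge\rho B'(j)\quad(j\in\Z,\ j<0).
\end{equation}
\end{lemma}

\section{From families to pairs}\label{sec:reduction}

\subsection{Removing a coordinate}

Let $h$ be a rising function on $2^{[d]}$ and write $S=S_{d-1}$. A set $F\subseteq[d-1]$ is \emph{central} for $h$ if
\[
 h_0(F)=S(F)-\hf\quad\text{and}\quad h_1(F)=S(F)+\hf .
\]
The complement of a central set is central.

\begin{lemma}\label{lem:remove}
Let $h:2^{[d]}\to\frac12\Z$ be rising and left-shifted. Let $\xi:2^{[d-1]}\to\{-1,0,1\}$ be a random odd $\preceq$-monotone function which is identically zero outside an event $\cE$ of probability $1/2$. Then there is a random rising left-shifted function $h':2^{[d-1]}\to\frac12\Z$ such that
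\begin{itemize}
\item[(i)] $h'(F)=S(F)+\xi(F)/2$ if $F$ is central;
\item[(ii)] otherwise $h'(F)=h_i(F)$, where $i\in\{0,1\}$ is uniformly distributed.
\end{itemize}
\end{lemma}
\begin{proof}
The window of the standard function $h-S_d$ at $F$ is
\[
 [a,b]=[h_0(F)-S(F),\ h_1(F)-S(F)].
\]
Its endpoints lie in $\frac12\Z$ and its length is at most one. Hence $a\ge0$, or $b\le0$, or $[a,b]=[-\frac12,\frac12]$, and the last case occurs exactly for central $F$.

Outside $\cE$, let $f(F)$ be the point of $[a,b]$ closest to zero. On $\cE$, let $f(F)=b$ if $a\ge0$, let $f(F)=a$ if $b\le0$, and let $f(F)=\xi(F)/2$ if $F$ is central. In both cases $f$ is odd.

Since $a$ and $b$ are $\preceq$-monotone, so is $f$ outside $\cE$. On $\cE$, the only comparisons that are not immediate are those between a central set and a non-central one. If $F$ is central and $F\preceq F'$ with $F'$ not central, then the window at $F'$ has right endpoint at least $\frac12$, so $f(F')\ge\frac12\ge f(F)$. The case $F'\preceq F$ is symmetric. By Lemma~\ref{lem:window}, $f$ is standard, and $h'=f+S$ has the required properties.
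\end{proof}

\subsection{Absorbing a coordinate}

A \emph{rounding} of a number $v>0$ is a random variable $v'$ equal to $v+\frac12$ with some probability $\theta$ and to $v-\frac12$ otherwise. Whenever we replace $v$ by $v'$, we also replace $-v$ by $-v'$.

\begin{lemma}\label{lem:round}
Let $N\ge0$, $\Phi=\Phi_{N,q}$, $0<v\in\Lambda_{N,q}$ and $0\le\eps\le1$. There are a rounding $v'$ of $v$ and a number $\Delta\ge0$ such that
\[
 \E\,\Phi(v')-\Phi(v)\ge\eps\Delta,\qquad \E\,\Phi(-v')-\Phi(-v)\ge(1-\eps)\Delta .
\]
If $y$ is admissible for $q$ and $y\le N\le y+2v$, then $\Delta\ge2\gamma(y,q)\Phi(-v)$.
\end{lemma}
\begin{proof}
Put $i=\frac{N-q}2+v$ and $i'=\frac{N-q}2-v$. If $i'<0$, then $\Phi(-v)=0$, and we take $\theta=1$ and $\Delta=0$. Otherwise $0\le i'<i\le N-q$, and we take
\begin{equation}\label{eq:theta}
 \theta=\frac{i+1+\eps(q-1)}{N+1}.
\end{equation}
Then
\[
 \E\,\Phi(v')-\Phi(v)=2^{-N-1}\Bigl(\theta\binom N{i+1}-(1-\theta)\binom Ni\Bigr)
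 =2^{-N-1}\binom{N+1}{i+1}\Bigl(\theta-\frac{i+1}{N+1}\Bigr).
\]
The same formula holds for $-v$, with $(i',1-\theta)$ in place of $(i,\theta)$. As $i+i'=N-q$, the last factors in the two formulas are $\eps\frac{q-1}{N+1}$ and $(1-\eps)\frac{q-1}{N+1}$. Since $i>i'$ and $i+i'+2\le N+1$, we have $\binom{N+1}{i+1}\ge\binom{N+1}{i'+1}$. So we may take
\[
 \Delta=2^{-N-1}\binom{N+1}{i'+1}\frac{q-1}{N+1}=\frac{q-1}{2(i'+1)Q(N,i')}\,\Phi(-v).
\]
If $y=q+2s$ and $y\le N\le y+2v$, then $i'\le s$ and $Q(N,i')\le Q(y,s)$. The last assertion now follows from \eqref{eq:gammaA}.
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $N\ge0$, $d\ge2$, and let $g:2^{[d]}\to\Lambda_{N,q}$ be standard. There is a random standard function $g':2^{[d-1]}\to\Lambda_{N+1,q}\cup\{0\}$ with
\[
 \E\,\Phi_{N,q}(g'(F))\ge\hf\bigl(\Phi_{N,q}(g_0(F))+\Phi_{N,q}(g_1(F))\bigr)\qquad(F\subseteq[d-1]).
\]
If $N<q$, then $g'$ can be taken with values in $\Lambda_{N+1,q}$. If $g$ does not depend on the first $b\le d-2$ coordinates, then neither does $g'$.
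\end{lemma}
\begin{proof}
For each positive $v\in\Lambda_{N,q}$ choose a rounding $v'$ by Lemma~\ref{lem:round}. If $g_0(F)=g_1(F)+1$, put $g'(F)=g_1(F)+\frac12$; equality then holds by linearity. If $g_0(F)=g_1(F)=\pm v$ with $v>0$, put $g'(F)=\pm v'$. If $g_0(F)=g_1(F)=0$, put $g'(F)=0$. This is an odd non-decreasing function of $g_0+g_1$ with values in the windows, so it is standard.

If $N<q$ and $0\in\Lambda_{N,q}$, then $\Phi_{N,q}(0)=0$. In this case we change the last rule: when $g_0(F)=g_1(F)=0$, put $g'(F)=-\frac12$ if $d-1\in F$ and $g'(F)=\frac12$ otherwise. The function is still odd and $\preceq$-monotone with values in the windows, and the inequality is trivial for these sets. The last assertion is clear from the construction.
\end{proof}

\subsection{The reduction}

\begin{proposition}\label{prop:reduction}
Suppose that $m=n-p-q$ is odd and positive. If $m=1$, then $w(n,p,q)\le w(p,p)w(q,q)$. If $m\ge3$, then $w(n,p,q)\le M_{m-2}(p,q)$.
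\end{proposition}
\begin{proof}
Let $\cF$ be a largest $(p,q)$-family. We may assume that it is left-shifted.

\emph{Step 1: encoding $\cF$ by a pair.}
Put $Z=[p+1,n]$. We claim that $|Z\setminus(E\cup E')|\ge q$ for all $E,E'\in\cF$. Indeed, if some $i\le p$ lies outside $E\cup E'$, then $E\cap E'$ contains an element $j>p$. Replacing $j$ by $i$ in $E$ gives a member of $\cF$ and does not change $Z\cap(E\cup E')$. So we may assume that $[p]\subseteq E\cup E'$, and then the claim is the $q$-union property.

For $F\subseteq[n]$ define
\[
 \varphi(F)=\frac q2-\min_{E\in\cF}|Z\cap(F\setminus E)|,\qquad \varphi^*(F)=-\varphi(F^c).
\]
Every element of $Z\setminus(E\cup E')$ lies in $F\setminus E$ or in $F^c\setminus E'$. Hence $\varphi(F)+\varphi(F^c)\le0$, that is, $\varphi\le\varphi^*$. If $q$ is even, let $\psi=0$. If $q$ is odd, let $\psi(F)=-\frac12$ for $n\in F$ and $\psi(F)=\frac12$ otherwise. The three functions $\varphi,\psi,\varphi^*$ take values in $\Lambda_{0,q}$, depend only on $Z$, and drop by $0$ or $1$ when an element is added. Their pointwise median $G$ has the same properties. It is odd, and $G\ge\varphi=q/2$ on $\cF$.

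The mirror construction gives a rising $H:2^{[n]}\to\Lambda_{0,p}$ which does not depend on the last $q$ coordinates and satisfies $H\ge p/2$ on $\cF$. Since $\Phi_{0,t}(u)=1$ for $u\ge t/2$, we have $\mu(\cF)\le V_{0,0}(H,G)$. By Lemma~\ref{lem:shift}, we may assume that $H$ and $G$ are left-shifted.

\emph{Step 2: absorbing $p+q$ coordinates.}
Apply Lemma~\ref{lem:absorb} to $G$ successively for $N=0,1,\ldots,q-1$. Each time, $H$ does not depend on the absorbed coordinate. So by \eqref{eq:agree} some outcome $G'$ satisfies $V_{0,N+1}(H,G')\ge V_{0,N}(H,G)$, where $H$ is restricted to the remaining coordinates. The resulting function $G$ still does not depend on the first $p$ coordinates, so we can absorb these into $H$ by the mirror version. After relabelling, we obtain a left-shifted integer-valued pair $(H,G)$ on $[m]$ with
\[
 \mu(\cF)\le V_{p,q}(H,G).
\]
If $m=1$, then $H$ and $G$ vanish, since they are odd and integer-valued with increments at most one. The value is then $w(p,p)w(q,q)$.

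\emph{Step 3: the two end coordinates.}
Let $m\ge3$. As $H$ and $S_{m-1}$ are integer-valued, no set is central for $H$. Apply Lemma~\ref{lem:remove} with $\xi=0$, and regard the outcome as a function on $2^{[m]}$ which does not depend on $m$. The expected value of the pair does not decrease, because
\begin{equation}\label{eq:cheb}
 \frac{a_0+a_1}2\cdot\frac{b_0+b_1}2=\frac{a_0b_0+a_1b_1}2+\frac{(a_1-a_0)(b_0-b_1)}4
\end{equation}
and the last term is non-negative when $a_0\le a_1$ and $b_0\ge b_1$. So we may assume that $H$ does not depend on $m$. By the mirror argument, we may also assume that $G$ does not depend on $1$. Both functions are still integer-valued. For $F\subseteq[2,m-1]$ put
\[
 h(F)=\hf\bigl(H(F)+H(F\cup\{1\})\bigr),\qquad g(F)=\hf\bigl(G(F)+G(F\cup\{m\})\bigr).
\]
This is a pair on $m-2$ coordinates. Since $\Phi_{p,p}$ and $\Phi_{q,q}$ are linear between consecutive integers, $V_{p,q}(h,g)=V_{p,q}(H,G)$.
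\end{proof}

\subsection{A normal form}

\begin{lemma}\label{lem:normal}
Let $d\ge1$, and let $x,y$ be admissible for $p,q$, respectively. Then $M_d(x,y)$ is attained by a left-shifted pair $(h,g)$ such that $h$ takes values in $\frac12\Z$ and $g$ takes values in $\{0\}\cup(\frac12+\Z)$.
\end{lemma}
\begin{proof}
Let $U$ be uniform in $(0,1)$. For $u=i+z$ with $i\in\Z$ and $|z|\le\frac12$, put $R(u)=i$ if $2|z|<U$ and $R(u)=i+\frac12\sgn z$ otherwise. The map $R$ is odd and non-decreasing, and $R(u+1)=R(u)+1$. Also $\E\,\Phi(R(u))=\Phi(u)$ whenever $\Phi$ is linear between consecutive integers. Composing the two functions of an optimal pair with independent copies of $R$, we obtain an optimal pair $(h,g)$ with values in $\frac12\Z$.

Define an integer-valued falling function on $2^{[d+1]}$ by $G_0=\lceil g\rceil$ and $G_1=\lfloor g\rfloor$. Regard $h$ as a function on $2^{[d+1]}$ which does not depend on $d+1$. Then $V_{x,y}(h,G)=V_{x,y}(h,g)$. Now apply Lemma~\ref{lem:shift} to $(h,G)$, and then Lemma~\ref{lem:absorb} with $N=y$ to the new $G$. Some outcome is a pair on $[d]$ of the required form and of value at least $M_d(x,y)$.
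\end{proof}

\section{Transferring two coordinates}\label{sec:transfer}

\begin{proposition}\label{prop:transfer}
Let $x,y$ be admissible for $p,q$, respectively, and suppose that $\gamma(x,p)\le\gamma(y,q)$. Then $M_1(x,y)\le w(x,p)\,w(y+2,q)$, and
\[
 M_d(x,y)\le M_{d-2}(x,y+2)\qquad\text{for every odd }d\ge3.
\]
\end{proposition}

The proof occupies this section. We use the notation of Section~\ref{subsec:binomial}, and $(h,g)$ is an optimal pair as in Lemma~\ref{lem:normal}.

First let $d=1$. The value is $\frac12(A(-a)B(b)+A(a)B(-b))$ with $a,b\in\{0,\frac12\}$. If $a=0$ or $b=0$, it is at most
\[
 (1+\gamma_B)A(0)B(0)=A(0)B'(0)=w(x,p)\,w(y+2,q).
\]
If $a=b=\frac12$, then by \eqref{eq:Ak} it equals
\[
 A(0)B'(0)-\hf D(0)\bigl(\pi_0B(\hf)-(1-\pi_0)B(-\hf)\bigr),
\]
and the bracket is non-negative by \eqref{eq:ratio}. This proves the first assertion.

From now on $d\ge3$ is odd. We construct independent random functions $g''$ and $h''$ on $2^{[d-2]}$ which form a pair and satisfy
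\begin{equation}\label{eq:goal}
 \E\,V_{x,y+2}(h'',g'')\ge V_{x,y}(h,g).
\end{equation}

\subsection{The new falling function}

The \emph{type} of $F\subseteq[d-1]$ is $(g_0(F),g_1(F))$. The type of $F^c$ is then $(-g_1(F),-g_0(F))$. There are five classes of types:
\begin{center}
\begin{tabular}{ll}
I & $(0,0)$;\\
II & $(\frac12,-\frac12)$;\\
III & $(\frac12,0)$ and $(0,-\frac12)$;\\
IV & $(v,v)$ with $v$ a half-integer;\\
V & $(j+\frac12,j-\frac12)$ with $j$ a non-zero integer.
\end{tabular}
\end{center}
We define a random odd function $g'$ on $2^{[d-1]}$ whose value depends only on the type. Put $g'=0$ in classes I and II, and $g'=j$ in class V. On the types $(\pm v,\pm v)$ with $v\ge\frac32$, put $g'=\pm v'$, where $v'$ is given by Lemma~\ref{lem:round} with $N=y+1$ and $\eps=(1-\lambda)/2$. The remaining types are treated jointly. Let
\[
 \alpha=\frac12-\frac{\lambda(q-2)}{2(y+2)},\qquad \beta=\frac{1-\lambda}{2(s+q+1)}.
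\]
The values of $g'$ on the types $(\frac12,0)$ and $(\frac12,\frac12)$ are, respectively,
\[
 \hf\text{ and }1\ \text{ with probability }\alpha,\qquad
 0\text{ and }\hf\ \text{ with probability }\beta,\qquad
 0\text{ and }0\ \text{ otherwise}.
\]
The values on $(0,-\frac12)$ and $(-\frac12,-\frac12)$ are the negatives of these.

In every outcome, $g'$ is an odd non-decreasing function of $g_0+g_1$ with values in the windows. So $g'$ is standard, and its values lie in $\Z\cup\{\pm\frac12\}$. Let
\[
 \Gamma(F)=\E\,B'(g'(F))-\hf\bigl(B(g_0(F))+B(g_1(F))\bigr),\qquad
 \kappa=\frac{(q-2)(y+1)}{(q-1)(y+2)}\in[0,1).
\]

\begin{claim}\label{cl:first}
In class \textup{I}, $\Gamma=\gamma_BB(0)$. In classes \textup{II} and \textup{V}, $\Gamma=0$. Moreover,
\begin{align*}
 \Gamma&=\hf(1-\lambda\kappa)\gamma_BB(0)\ \text{ on }(\hf,0),&
 \Gamma&=\hf(1+\lambda\kappa)\gamma_BB(0)\ \text{ on }(0,-\hf),\\
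 \Gamma&\ge(1-\lambda)\gamma_BB(-v)\ \text{ on }(v,v),&
 \Gamma&\ge(1+\lambda)\gamma_BB(-v)\ \text{ on }(-v,-v),
\end{align*}
for every positive half-integer $v$. In particular, $\Gamma\ge0$ everywhere.
\end{claim}
\begin{proof}
Class I is \eqref{eq:gammaB}, and classes II and V follow from \eqref{eq:pascal}. In class III, use $B'(\pm\frac12)=B(\pm\frac12)=B'(0)\pm\delta/2$. On $(\frac12,0)$ and $(0,-\frac12)$, respectively, this gives
\[
 \Gamma=\hf\bigl(B'(0)-B(0)\bigr)\pm\hf(\alpha-\hf)\delta ,
\]
and \eqref{eq:gammaB} turns these into the stated values. In class IV with $v\ge\frac32$, the bounds come from Lemma~\ref{lem:round}.

Finally let $v=\frac12$. By Lemma~\ref{lem:B}, the values of $\Gamma$ on $(\frac12,\frac12)$ and $(-\frac12,-\frac12)$ are
\[
 \Gamma_+=\frac\delta2\bigl(\alpha\nu_+-(1-\alpha-\beta)\bigr),\qquad
 \Gamma_-=\frac\delta2\bigl((1-\alpha-\beta)-\alpha\nu_-\bigr).
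\]
Put $L=\frac{(q-1)\delta}{4(s+q+1)}$. By \eqref{eq:gammaB}, it suffices to show that $\Gamma_\pm\ge(1\mp\lambda)L$. Both sides are affine in $\lambda$, so we only check $\lambda=1$ and $\lambda=0$. For $\lambda=1$ we have $\alpha=1/(1+\nu_+)$ and $\beta=0$, so
\[
 \Gamma_+=0,\qquad \Gamma_-=\frac{\delta(\nu_+-\nu_-)}{2(1+\nu_+)}=2L.
\]
For $\lambda=0$ we get
\[
 \Gamma_+=\frac\delta4\Bigl(\frac{q-2}{s+2}+\frac1{s+q+1}\Bigr)\ge L,\qquad \Gamma_-=L.\qedhere
\]
\end{proof}

Next we absorb the coordinate $d-1$. For each integer $j\ge1$, let $j'$ be the rounding given by Lemma~\ref{lem:round} with $N=y+2$ and $\eps=0$, chosen independently of $g'$. For $E\subseteq[d-2]$, define $g''(E)$ in terms of $(g'_0(E),g'_1(E))$ as follows.
\begin{itemize}
\item On $(\pm j,\pm j)$ with an integer $j\ge1$, put $g''=\pm j'$.
\item On $(1,\frac12)$, put $g''=1$ if $1$ is rounded up and $g''=\frac12$ otherwise. On $(-\frac12,-1)$ take the negative of this value.
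\item In all other cases, put $g''=\frac12(g'_0+g'_1)$.
\end{itemize}
This is an odd non-decreasing function of $g'_0+g'_1$ with values in the windows of $g'$. So $g''$ is standard. Let
\[
 \Gamma'(E)=\E\bigl[B''(g''(E))\bigm|g'\bigr]-\hf\bigl(B'(g'_0(E))+B'(g'_1(E))\bigr).
\]

\begin{claim}\label{cl:second}
We always have $\Gamma'\ge0$. If $g'_0=g'_1=j$ for an integer $j\le-1$, then $\Gamma'\ge\gamma_BB'(j)$. If $(g'_0,g'_1)=(-\frac12,-1)$, then $\Gamma'\ge\frac12\gamma_BB'(-1)$.
\end{claim}
\begin{proof}
If $g'_0-g'_1=1$, then $\Gamma'=0$ by \eqref{eq:pascal}. If $|g'_0|,|g'_1|\le\frac12$, then $\Gamma'\ge0$ by \eqref{eq:pascal}, since $B'$ is convex on $[-1,1]$. If $g'_0=g'_1$ is a non-zero integer, apply Lemma~\ref{lem:round} and note that $B''=B'$ on $\Z$.

Two cases remain. By \eqref{eq:theta}, the number $1$ is rounded up with probability $\theta=\frac{s+3}{y+3}$. On $(1,\frac12)$, by \eqref{eq:pascal} and Lemma~\ref{lem:B},
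\[
 \Gamma'=\frac\delta4\bigl(\theta\nu_+-(1-\theta)\bigr)\ge0,
\]
because $\theta\ge\frac{s+2}{y+2}=\frac1{1+\nu_+}$. On $(-\frac12,-1)$,
\[
 \Gamma'=\frac\delta4\bigl((1-\theta)-\theta\nu_-\bigr)
 =\frac{\delta}{4(y+3)}\Bigl(s+q-\frac{(s+3)(s+1)}{s+q+1}\Bigr)\ge\frac{(q-1)\delta}{4(y+3)},
\]
because $s+3\le s+q+1$. Since $y+3\le2(s+q+1)$, \eqref{eq:gammaB} shows that this is at least $\frac12\gamma_BB(-\frac12)\ge\frac12\gamma_BB'(-1)$.
\end{proof}

\subsection{The new rising function}

Let $\sigma_0\in[0,\eta]$ be a number to be chosen in Claim~\ref{cl:sigma}. For $F\subseteq[d-1]$ define
\[
 \sigma(F)=\sgn\bigl(g_0(F)+g_1(F)\bigr)\cdot
 \begin{cases}\sigma_0&\text{in class III},\\ \eta&\text{otherwise},\end{cases}
 \qquad
 \pi(F)=\begin{cases}\pi_0+\sigma(F)&\text{if }\sigma(F)\ge0,\\ \pi_0+\sigma(F)/\rho&\text{if }\sigma(F)<0.\end{cases}
\]
The function $\sigma$ is odd and $\preceq$-monotone. In classes I and II we have $\pi=\pi_0$. In classes IV and V we have $\pi=\frac12$ if $g_0+g_1>0$, and $\pi=\pi_0-\eta/\rho=\frac1{2\rho}$ if $g_0+g_1<0$.

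Since $d$ is odd, $S=S_{d-1}$ is integer-valued. Put
\[
 a(F)=\begin{cases}
 A(k-\hf)+\pi(F)D(k)&\text{if $F$ is central for $h$ and }k=S(F),\\[2pt]
 \hf\bigl(A(h_0(F))+A(h_1(F))\bigr)&\text{if $F$ is not central.}
 \end{cases}
\]
In both cases $A(h_0(F))\le a(F)\le A(h_1(F))$.

\begin{claim}\label{cl:h}
There is a random rising function $h''$ on $2^{[d-2]}$ such that
\[
 \E\,A(h''(E))\ge\hf\bigl(a(E)+a(E\cup\{d-1\})\bigr)\qquad(E\subseteq[d-2]).
\]
\end{claim}
\begin{proof}
Let $U_1,U_2$ be independent and uniform in $[0,1]$, and put $\tau_j=\min\{\pi_0,\frac j{p+r+j}\}$ for $j\ge0$. For $F\subseteq[d-1]$ and $k=S(F)$, define
\[
 \zeta(F)=\begin{cases}-\sgn k&\text{if }U_2<\tau_{|k|},\\0&\text{otherwise,}\end{cases}
 \qquad
 \xi(F)=\begin{cases}\sgn\sigma(F)&\text{if }(1-\pi_0)U_1<|\sigma(F)|,\\ \zeta(F)&\text{otherwise.}\end{cases}
\]
As $-S$ and $\sigma$ are odd and $\preceq$-monotone and $\tau_j$ is non-decreasing, $\zeta$ and $\xi$ are odd and $\preceq$-monotone. Let $\cE$ be the event that $(1-\pi_0)U_1<\eta$ or $U_2<\pi_0$. Then $\xi$ vanishes outside $\cE$, and the complement of $\cE$ has probability $1-\pi_0-\eta=\frac12$. Let $h'$ be given by Lemma~\ref{lem:remove}.

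We first show that
\begin{equation}\label{eq:zeta}
 \E\,A(k+\zeta(F)/2)\ge\bar A(k).
\end{equation}
For $k\ge0$, by \eqref{eq:Ak} the left side is $A(k-\frac12)+(1-\tau_k)\frac{r+1+k}{x+1}D(k)$, and
\[
 (1-\tau_k)(r+1+k)\ge\frac{(p+r)(r+1+k)}{p+r+k}\ge r+1 .
\]
For $k=-j$ with $1\le j\le r+1$ we have $\tau_j=\frac j{p+r+j}$, and the left side is
\[
 A(k+\hf)-(1-\tau_j)\frac{p+r+j}{x+1}D(k)=A(k+\hf)-(1-\pi_0)D(k)=\bar A(k).
\]
For $k<-r-1$ both sides vanish. This proves \eqref{eq:zeta}.

Let $F$ be central and put $\tau=|\sigma(F)|/(1-\pi_0)$. By \eqref{eq:zeta}, $\E\,A(h'(F))-A(k-\frac12)$ is at least $(\tau+(1-\tau)\pi_0)D(k)$ if $\sigma(F)\ge0$, and at least $(1-\tau)\pi_0D(k)$ if $\sigma(F)<0$. In both cases the bound equals $\pi(F)D(k)$. Hence $\E\,A(h'(F))\ge a(F)$. For non-central $F$ this holds with equality.

Now apply Lemma~\ref{lem:remove} to $h'$, with the zero function in place of $\xi$ and with fresh randomness, and call the result $h''$. If $E$ is central for $h'$, then $h'_0(E)$ and $h'_1(E)$ are consecutive integers, because $S_{d-2}(E)$ is a half-integer. In this case $h''(E)$ is their mean, and $A$ is linear between them. So for every $E$,
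\[
 \E\bigl[A(h''(E))\bigm|h'\bigr]=\hf\bigl(A(h'_0(E))+A(h'_1(E))\bigr).
\]
Taking expectations proves the claim.
\end{proof}

We choose $h''$ independently of $(g',g'')$.

\subsection{Comparison of the values}

For $F\subseteq[d-1]$ and $E=F\setminus\{d-1\}$, put
\[
 b(F)=\begin{cases}a(F)-A(h_0(F))&\text{if }d-1\in F,\\ A(h_1(F))-a(F)&\text{if }d-1\notin F,\end{cases}
\]
and
\begin{align*}
 T(F)&=a(F)\,\E\,B'(g'(F))-\hf\bigl(A(h_0(F))B(g_0(F))+A(h_1(F))B(g_1(F))\bigr),\\
 T'(F)&=\E\Bigl[a(F)\Gamma'(E)+\hf\,b(F)\bigl(B'(g'_0(E))-B'(g'_1(E))\bigr)\Bigr].
\end{align*}
These are the gains attributed to $F$ at the coordinates $d$ and $d-1$, respectively. Note that $T'(F)\ge0$ by Claim~\ref{cl:second}.

\begin{claim}\label{cl:sum}
$\displaystyle \E\,V_{x,y+2}(h'',g'')-V_{x,y}(h,g)\ge2^{-(d-1)}\sum_{F\subseteq[d-1]}\bigl(T(F)+T'(F)\bigr)$.
\end{claim}
\begin{proof}
Fix $E\subseteq[d-2]$ and put $F_0=E$, $F_1=E\cup\{d-1\}$. Write $a_i=a(F_i)$ and $B'_i=B'(g'(F_i))$. Since $h$ is left-shifted, $h_0(F_1)\ge h_1(F_0)$. Therefore $a_1-a_0\ge b(F_0)+b(F_1)$. By Claim~\ref{cl:h}, independence and \eqref{eq:cheb},
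\begin{align*}
 \E\bigl[A(h''(E))B''(g''(E))\bigm|g'\bigr]
 &\ge\frac{a_0+a_1}2\Bigl(\frac{B'_0+B'_1}2+\Gamma'(E)\Bigr)\\
 &\ge\frac12\sum_{i=0}^1\Bigl(a_iB'_i+a_i\Gamma'(E)+\hf\,b(F_i)(B'_0-B'_1)\Bigr).
\end{align*}
Take expectations, average over $E$, and subtract $V_{x,y}(h,g)$.
\end{proof}

If $F$ is not central, then $T(F)\ge a(F)\Gamma(F)\ge0$ by \eqref{eq:cheb} and Claim~\ref{cl:first}. If $F$ is central and $k=S(F)$, then, omitting the argument $F$,
\begin{align}
 T&=a\,\Gamma+\hf D(k)\bigl(\pi B(g_0)-(1-\pi)B(g_1)\bigr)\label{eq:T1}\\
  &=\Gamma\bar A(k)-\ell D(k),\label{eq:T2}
\end{align}
where
\[
 \ell=\hf\bigl((1-\pi_0)B(g_1)-\pi_0B(g_0)\bigr)-(\pi-\pi_0)\,\E\,B'(g').
\]
The number $\ell$ depends only on the type and on $\sigma_0$. Let $\ell_+$ and $\ell_-$ be its values on the types $(\frac12,0)$ and $(0,-\frac12)$.

\begin{claim}\label{cl:sigma}
One can choose $\sigma_0\in[0,\eta]$ so that $\ell_+\le\frac12(1-\kappa)\eta B(0)$ and $\ell_-\le\frac12(1+\kappa)\eta B(0)$.
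\end{claim}
\begin{proof}
For $\sigma_0=0$, \eqref{eq:ratio} gives
\[
 \ell_++\ell_-=\eta B(0)+\hf\bigl((1-\pi_0)B(-\hf)-\pi_0B(\hf)\bigr)\le\eta B(0).
\]
It also gives $B(-\frac12)=\frac12(B(0)+B(-1))\le B(0)/(2(1-\pi_0))$, so that $\ell_-\le\frac12\eta B(0)$ for $\sigma_0=0$.

As $\sigma_0$ grows, $\ell_+$ decreases at a rate of at least $B'(0)$, while $\ell_-$ increases at a rate of at most $B'(0)/\rho$. So $\ell_++\ell_-\le\eta B(0)$ throughout. For $\sigma_0=\eta$ we have $\ell_+=\frac14(B(0)-B(\frac12))-\eta\Gamma\le0$.

Take the least $\sigma_0\in[0,\eta]$ for which the required bound on $\ell_+$ holds. If $\sigma_0=0$, the bound on $\ell_-$ has been proved. Otherwise the bound on $\ell_+$ holds with equality, and the bound on $\ell_-$ follows from the bound on the sum.
\end{proof}

Fix this $\sigma_0$. By Claim~\ref{cl:sum}, the next claim implies \eqref{eq:goal} and completes the proof of Proposition~\ref{prop:transfer}.

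\begin{claim}\label{cl:pairs}
If $F$ is central and $g_0(F)+g_1(F)\le0$, then $T(F)+T(F^c)+T'(F)\ge0$.
\end{claim}
\begin{proof}
Put $k=S(F)$. The set $F^c$ is central, and $S(F^c)=-k$. We use Claim~\ref{cl:first} throughout, together with $\gamma_BK\ge\gamma_AK=\eta$.

\emph{Class I.} On both sets, $\Gamma=\gamma_BB(0)$ and $\ell=\eta B(0)$. By \eqref{eq:T2} and \eqref{eq:pair} with $c=0$,
\[
 T(F)+T(F^c)=B(0)\Bigl(\gamma_B\bigl(\bar A(k)+\bar A(-k)\bigr)-\eta\bigl(D(k)+D(-k)\bigr)\Bigr)\ge0 .
\]

\emph{Class II.} On both sets $\Gamma=0$, and $\ell\le0$ by \eqref{eq:ratio}.

\emph{Class III.} Here $F$ has type $(0,-\frac12)$. By \eqref{eq:T2} and Claim~\ref{cl:sigma}, $T(F)+T(F^c)$ is at least
\[
 \frac{B(0)}2\Bigl(\gamma_B\bigl((1+\lambda\kappa)\bar A(k)+(1-\lambda\kappa)\bar A(-k)\bigr)-\eta\bigl((1+\kappa)D(k)+(1-\kappa)D(-k)\bigr)\Bigr).
\]
This is non-negative by \eqref{eq:pair} with $c=\kappa$.

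\emph{Class IV.} Let $F$ have type $(-v,-v)$. Then $\pi(F^c)=\frac12$ and $\frac12-\pi(F)=\eta(1+1/\rho)$. Also $a(F^c)\ge\bar A(-k)$ and $a(F)=\bar A(k)-\eta D(k)/\rho\ge0$. By \eqref{eq:T1},
\begin{align*}
 T(F^c)&\ge(1-\lambda)\gamma_AB(-v)\bar A(-k),\\
 T(F)&\ge(1+\lambda)\gamma_AB(-v)\Bigl(\bar A(k)-\frac\eta\rho D(k)\Bigr)-\eta\Bigl(1+\frac1\rho\Bigr)B(-v)D(k).
\end{align*}
Adding these and using \eqref{eq:pair} with $c=1$, we obtain
\[
 T(F)+T(F^c)\ge\eta B(-v)D(k)\Bigl(1-\frac{1+2\gamma_A}\rho\Bigr),
\]
which is non-negative by \eqref{eq:gammaA}.

\emph{Class V.} Let $F$ have type $(j+\frac12,j-\frac12)$ with $j\le-1$, so that $g'(F)=j$ in every outcome. By \eqref{eq:pascal} and \eqref{eq:ratio}, $B(j-\frac12)\le2\pi_0B'(j)$. Hence
\begin{equation}\label{eq:increment}
 B(j+\hf)-B(j-\hf)\ge4\eta B'(j),
\end{equation}
and by \eqref{eq:T1}
\[
 T(F)=D(k)\bigl(\pi(F)B'(j)-\hf B(j-\hf)\bigr)\ge-W,\qquad\text{where }W=\frac\eta\rho D(k)B'(j).
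\]
For the complement, \eqref{eq:T1} gives
\[
 T(F^c)=\tfrac14D(-k)\bigl(B(-j+\hf)-B(-j-\hf)\bigr)\ge\eta D(-k)B'(j).
\]
Here we used \eqref{eq:increment} and the first inequality of \eqref{eq:kpos}, applied to $B$. If $k\le0$, then $D(-k)\ge D(k)$, so $T(F^c)\ge W$ and we are done.

Let $k>0$. It suffices to show that $T'(F)\ge W$. By \eqref{eq:kpos}, $a(F)\ge(K-\eta/\rho)D(k)$. Since $K(\rho-1)\ge\pi_0(\rho-1)=2\eta$, this gives $a(F)\ge KD(k)/\rho$, and so
\begin{equation}\label{eq:aW}
 a(F)\,\gamma_BB'(j)\ge W.
\end{equation}
Also $b(F)=D(k)/(2\rho)$ if $d-1\in F$, and $b(F)\ge D(k)/2$ otherwise. Put $E=F\setminus\{d-1\}$. We check that the expression inside the expectation defining $T'(F)$ is at least $W$ in every outcome of $g'$. Since $g'$ is standard with values in $\Z\cup\{\pm\frac12\}$, there are four possibilities for $(g'_0(E),g'_1(E))$.
\begin{itemize}
\item It is $(j,j)$. Then $a(F)\Gamma'(E)\ge W$ by Claim~\ref{cl:second} and \eqref{eq:aW}.
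\item It is $(j+1,j)$, and $d-1\in F$. By \eqref{eq:ratio}, the second term is at least $\frac{\rho-1}{4\rho}D(k)B'(j)$. This is at least $W$ because $\eta\le(\rho-1)/4$.
\item It is $(j,j-1)$, and $d-1\notin F$. By \eqref{eq:ratio}, the second term is at least $\frac14(1-\frac1\rho)D(k)B'(j)\ge W$.
\item It is $(-\frac12,-1)$, with $j=-1$ and $d-1\in F$. The first term is at least $W/2$ by Claim~\ref{cl:second} and \eqref{eq:aW}. By \eqref{eq:increment},
\[
 B'(-\hf)-B'(-1)=\hf\bigl(B(-\hf)-B(-\tfrac32)\bigr)\ge2\eta B'(-1),
\]
so the second term is also at least $W/2$.
\end{itemize}
Thus $T'(F)\ge W$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Since $x_j+y_j=p+q+2j\le n$, there are disjoint $X,Y\subseteq[n]$ of sizes $x_j$ and $y_j$. The sets $F\in\cK(n,X,p)$ with $F^c\in\cK(n,Y,q)$ form a $(p,q)$-family of measure $w(x_j,p)w(y_j,q)$. This gives the lower bound.

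For the upper bound, Fact~\ref{fact:parity} allows us to assume that $n-p-q=2j+1$. The case $j=0$ is part of Proposition~\ref{prop:reduction}. For $j\ge1$, apply Proposition~\ref{prop:reduction}, and then apply Proposition~\ref{prop:transfer} or its mirror version $j$ times, as dictated by \eqref{eq:greedy}. We obtain
\[
 w(n,p,q)\le M_{2j-1}(x_0,y_0)\le M_{2j-3}(x_1,y_1)\le\cdots\le M_1(x_{j-1},y_{j-1})\le w(x_j,p)\,w(y_j,q).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The product construction gives $w(n,p,q)\ge w(n_1,p)w(n_2,q)$ for every allowed partition, so we need one partition with equality. If $p=1$, take $n_1=1$ and use \eqref{eq:frankl}; the case $q=1$ is symmetric. If $p,q\ge2$, take $n_1=x_j$ and $n_2=n-x_j\in\{y_j,y_j+1\}$. Then $w(n_2,q)=w(y_j,q)$ by Theorem~\ref{thm:katona}, and Theorem~\ref{thm:greedy} gives equality.
\end{proof}

\appendix

\section{Proofs of the binomial estimates}\label{app:binomial}

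\begin{proof}[Proof of Lemma~\ref{lem:A}]
By \eqref{eq:agree}, $A(k+\frac12)=2^{-x-1}\binom{x+1}{\le r+1+k}$. Hence
\begin{equation}\label{eq:Dk}
 D(k)=2^{-x-1}\binom{x+1}{r+1+k}.
\end{equation}
Since $A(k)-A(k-\frac12)=2^{-x-1}\binom x{r+k}$, we get \eqref{eq:Ak}. In particular $\bar A(0)=A(0)=KD(0)$ and $K\ge\pi_0$. By \eqref{eq:pascal} and \eqref{eq:agree},
\[
 w(x+2,p)=\Phi_{x+1,p}(0)=A(-\hf)+\hf D(0)=A(0)+\eta D(0).
\]
So $\gamma_A=\eta/K$. The second formula for $\gamma_A$ follows from $\eta D(0)=\frac{p-1}{4(r+1)}2^{-x}\binom xr$, and the upper bound follows from $Q\ge1$.

The telescoping identity $\sum_{i\le r}(x+1-2i)\binom{x+1}i=(r+1)\binom{x+1}{r+1}$ gives
\begin{equation}\label{eq:tail}
 A(-\hf)\le\frac{r+1}{p+1}D(0).
\end{equation}
Thus $K\le\frac1{\rho-1}+\frac1{\rho+1}=\frac{2\rho}{\rho^2-1}$, which says that $\lambda\le1$. This proves \eqref{eq:gammaA}.

By \eqref{eq:Dk} and the unimodality of the binomial coefficients,
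\begin{equation}\label{eq:unimodal}
 D(i)\ge D(i')\qquad\text{whenever }i\ge i'\text{ and }i+i'\le p-1 .
\end{equation}
This includes the first part of \eqref{eq:kpos}. Put $\Delta(k)=\bar A(k)-\bar A(0)$. Its increments are
\[
 \Delta(i+1)-\Delta(i)=(1-\pi_0)D(i)+\pi_0D(i+1)\ge0 .
\]
For $i\ge0$, since $p\ge2$, \eqref{eq:unimodal} gives $D(i)\ge D(-i-1)$ and $D(i+1)\ge D(-i)$. So the increment at $i$ is at least the increment at $-i-1$, and therefore
\begin{equation}\label{eq:sym}
 \Delta(k)+\Delta(-k)\ge0\qquad(k\in\Z).
\end{equation}
Next,
\[
 \frac{\rho^2-1}{2\rho}\bigl(\Delta(i+1)-\Delta(i)\bigr)-\bigl(D(i+1)-D(i)\bigr)=\frac{\rho+1}{2\rho}\bigl(\rho D(i)-D(i+1)\bigr).
\]
By \eqref{eq:Dk}, the right side is non-negative for $i\ge0$ and non-positive for $i\le-1$. Summing between $0$ and $k$ and multiplying by $K$, we obtain
\begin{equation}\label{eq:tangent}
 KD(k)\le\bar A(0)+\lambda\Delta(k)\qquad(k\in\Z).
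\end{equation}
For $k\ge0$ the right side is at most $\bar A(k)$, which completes \eqref{eq:kpos}. Finally, by \eqref{eq:tangent}, the left side of \eqref{eq:pair} exceeds the right side by at least $(1-\lambda)(\Delta(k)+\Delta(-k))$. This is non-negative by \eqref{eq:sym}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
The statements about the values and slopes of $B'$ follow from \eqref{eq:agree} and from \eqref{eq:Dk} applied to $B$. Put $R=B(-\frac12)/\delta$ and $\eta'=\frac{q-1}{2(y+1)}$. The preceding proof, applied to $B$, gives
\[
 B(0)=\Bigl(R+\frac{s+1}{y+1}\Bigr)\delta=(R+\hf-\eta')\delta,\qquad
 B'(0)-B(0)=\gamma_BB(0)=\eta'\delta,\qquad R\le\frac{s+1}{q+1}.
\]
Hence $B(-\frac12)/B(0)\le\frac{y+1}{y+q+2}$, and \eqref{eq:gammaB} follows.

The bound on $R$ also gives $\eta'\le\frac1{2(2R+1)}$. So, with $\varrho=B(\frac12)/B(-\frac12)=1+1/R$,
\[
 \gamma_B=\frac{\eta'}{R+\frac12-\eta'}\le\frac1{4R(R+1)}=\frac{(\varrho-1)^2}{4\varrho}.
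\]
On the other hand, $\lambda\le1$ gives $\gamma_A=\eta/K\ge\frac{(\rho-1)^2}{4\rho}$. If $\gamma_A\le\gamma_B$, it follows that $\varrho\ge\rho$.

The ratio $\binom N{\le i-1}/\binom N{\le i}=1-1/Q(N,i)$ is non-decreasing in $i$. Hence $B(v)/B(v+1)$, where it is defined, is non-decreasing along the integers and along the half-integers. For negative half-integers $v$ this gives $B(v)\le B(v+1)/\varrho$. It also gives
\[
 \frac{B(-1)}{B(0)}\le\frac{B(-1)+B(0)}{B(0)+B(1)}=\frac1\varrho ,
\]
and so the same bound holds for negative integers $v$. This proves the first part of \eqref{eq:ratio}. The second part follows from it by \eqref{eq:pascal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABEK} R.~Ahlswede, C.~Bey, K.~Engel and L.~H.~Khachatrian, The $t$-intersection problem in the truncated Boolean lattice, \emph{European J. Combin.} 23 (2002), 471--487.

\bibitem{AK1} R.~Ahlswede and L.~H.~Khachatrian, The complete intersection theorem for systems of finite sets, \emph{European J. Combin.} 18 (1997), 125--136.

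\bibitem{AK2} R.~Ahlswede and L.~H.~Khachatrian, A pushing--pulling method: new proofs of intersection theorems, \emph{Combinatorica} 19 (1999), 1--15.

\bibitem{BSW} C.~Bang, H.~Sharp and P.~Winkler, On families of finite sets with bounds on unions and intersections, \emph{Discrete Math.} 45 (1983), 123--126.

\bibitem{CFW} F.~Chang, P.~Frankl and J.~Wang, Proving the optimality of the product construction for the intersection--union problem, arXiv:2610.25049 (2026).

\bibitem{DL} D.~E.~Daykin and L.~Lov\'asz, The number of values of a Boolean function, \emph{J. London Math. Soc.} (2) 12 (1976), 225--230.

\bibitem{Fi} Y.~Filmus, The weighted complete intersection theorem, \emph{J. Combin. Theory Ser. A} 151 (2017), 84--101.

\bibitem{F1} P.~Frankl, The proof of a conjecture of G.~O.~H.~Katona, \emph{J. Combin. Theory Ser. A} 19 (1975), 208--213.

\bibitem{F87} P.~Frankl, The shifting technique in extremal set theory, in \emph{Surveys in Combinatorics 1987}, London Math. Soc. Lecture Note Ser. 123, 81--110.

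\bibitem{FK} P.~Frankl and A.~Kupavskii, Perfect matchings in down-sets, arXiv:2201.03865 (2022).

\bibitem{FW} P.~Frankl and J.~Wang, Intersection-union families. (The range is quoted from \cite{CFW}.)

\bibitem{GW} J.~Gu and B.~Wu, Extremal $t$-intersecting families in the truncated Boolean lattice, arXiv:2611.25346 (2026).

\bibitem{K1} G.~O.~H.~Katona, Intersection theorems for systems of finite sets, \emph{Acta Math. Acad. Sci. Hungar.} 15 (1964), 329--337.

\bibitem{K2} G.~O.~H.~Katona, Extremal problems for hypergraphs, in \emph{Combinatorics}, Math. Centre Tracts 56, Amsterdam, 1974, 13--42.

\bibitem{Se} P.~D.~Seymour, On incomparable collections of sets, \emph{Mathematika} 20 (1973), 208--209.

\end{thebibliography}

\end{document}
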